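# Stable non-hyperbolicity of K3 surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every almost-complex structure $C^1$-close to the complex structure of a K3 surface admits a non-constant entire curve. If the Picard number is at most 19, such a curve passes through every point, and the Kobayashi pseudodistance of the perturbed structure vanishes identically. Non-hyperbolicity is also stable for very general hyperkähler manifolds of $K3^{[n]}$ type. Consequently, a compact Kähler surface which is a $C^1$-limit of hyperbolic almost-complex structures is minimal of general type. The curves are infinite chains of logarithmic sections of an elliptic fibration, glued by a shadowing theorem.

&nbsp;

On a compact manifold, hyperbolicity is an open condition on the almost-complex structure. There is therefore no general reason for entire curves to survive a perturbation. Bangert [Ba] showed that they do on the standard symplectic torus, for every tame structure. Biolley [Bi] took this as the starting point of a study of the **stability of non-hyperbolicity**. Using Floer cohomology, she obtained stability for certain Stein manifolds, their compact quotients and products, either for all compatible structures or on a $C^1$-neighbourhood of the standard one. Later results treat asymptotically standard manifolds [LW], products with $T^2$ [Ca], and surface bundles over $T^2$ [Ng].

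For compact manifolds, the known arguments use either a non-zero Gromov–Witten invariant or large discs in an infinite cover. **K3 surfaces** have neither: they are simply connected, and their Gromov–Witten invariants vanish in all non-zero classes. Their integrable structures are well understood. They are non-hyperbolic [V1], and their Kobayashi pseudodistance vanishes [KLV]. Recent preprints prove that they are Oka [O2], and that hyperbolic compact Kähler manifolds have ample canonical bundle [O1]. These arguments use integrability, and do not prevent an arbitrarily small non-integrable perturbation from being hyperbolic. We show that this does not happen.

**Theorem A.** *Let $(X,J_0)$ be any K3 surface. Every almost-complex structure $J$ in a $C^1$-neighbourhood of $J_0$ admits a non-constant $J$-holomorphic map $\mathbb C\to X$.*

**Theorem B.** *If $X$ has Picard number at most $19$, the neighbourhood can be chosen so that, for each $J$ in it, a non-constant entire $J$-curve passes through every point and the Kobayashi pseudodistance $d_J$ vanishes identically.*

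**Theorem C.** *The conclusion of Theorem A holds for the Hilbert schemes $X^{[n]}$ of elliptic K3 surfaces, and for very general hyperkähler manifolds of $K3^{[n]}$ type.*

K3 surfaces and their Enriques quotients were the missing cases of the following stable form of Kobayashi's conjecture for surfaces.

**Corollary D.** *A compact Kähler surface whose complex structure is a $C^1$-limit of hyperbolic almost-complex structures is minimal of general type.*

These results are local in $J$. We do not prove that *every* tame structure on a K3 surface is non-hyperbolic, which would be the full analogue of Bangert's theorem.

The idea is the following. Consider a cylinder winding around a fibre of an elliptic fibration. After a perturbation it drifts in the base, and may run into a singular fibre. To correct the drift we use holomorphic sections with two logarithmic poles. They are cylinders joining one fibre to a nearby one, and the displacement is a period of the holomorphic symplectic form. Finitely many periods suffice to push in every direction, so at each step one of them brings the cylinder back.

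Several ingredients have precedents. The sections are in the spirit of Kodaira's logarithmic transformations and of [BL]. Controlling a neutral direction by a choice among finitely many excursions is an idea from blenders and Arnold diffusion [BD, Mo]. Infinite chains of regular spheres were glued by Gournay [Go], and Moser [Ms] studied the persistence of lines in tori by KAM methods. The passage from special K3 surfaces to all of them follows [V1, KLV].

Section 1 fixes the definitions and recalls the results on periods that we need. Section 2 proves the shadowing theorem, and Section 3 constructs the cylinders to which it applies. Theorems A and B are proved in Section 4, and Theorem C and Corollary D in Section 5.

## 1. (Almost-)complex hyperbolicities and stability

Almost-complex structures are smooth throughout. A compact $(Y,J)$ is **hyperbolic** if every $J$-holomorphic map $\mathbb C\to Y$ is constant. By Brody's lemma, this is equivalent to $d_J$ being a distance [KO]. The pseudodistance $d_J$ vanishes along every entire curve.

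**Definition 1.1.** A compact complex manifold $(Y,J_0)$ is **stably non-hyperbolic** if no $J$ in some $C^1$-neighbourhood of $J_0$ is hyperbolic. It is **stably degenerate** if, for every $J$ in some such neighbourhood, $d_J\equiv0$ and every point lies on a non-constant entire $J$-curve.

The *period* of a hyperkähler manifold is the positive oriented plane $\Pi=\operatorname{Re}H^{2,0}$. For a K3 surface, it is rational exactly when the Picard number is $20$. The monodromy group has finite index in the orthogonal group of $H^2(Y,\mathbb Z)$.

**Theorem 1.2** (Verbitsky [V2]). *Let $\Gamma$ have finite index in the orthogonal group of a lattice of signature $(3,b)$, $b\ge2$, and let $\Pi$ be a positive oriented plane. If $\Pi$ contains no non-zero rational vector, then $\Gamma\Pi$ is dense. If its rational vectors form a line $\mathbb Qv$, the closure of $\Gamma\Pi$ contains every positive oriented plane containing $v$.*

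**Lemma 1.3.** *Let $Y,Y'$ be marked hyperkähler manifolds in one component of the moduli space. Assume that $Y$ is a K3 surface or that $\operatorname{Pic}Y=0$. Suppose that the period of $Y'$ lies in the closure of the monodromy orbit of the period of $Y$. Then each property of Definition 1.1 passes from $Y'$ to $Y$.*

*Proof.* Realize the Kuranishi family of $Y'$ by complex structures $J_t$ on a fixed manifold, depending smoothly on $t$. Their periods fill a neighbourhood of the period of $Y'$. So there are arbitrarily small $t$ whose period lies in the orbit. By the global Torelli theorem [Hu, Ma], $(Y',J_t)$ is then biholomorphic to $Y$. An open neighbourhood of $J_0$ as in Definition 1.1 is also a neighbourhood of $J_t$ for small $t$. ∎

## 2. Almost-complex tools: a shadowing theorem

### 2.1 Relays

Let $(Y,J_0)$ be a complex manifold of dimension $d$. Put $Z=\mathbb C/i\mathbb Z$, with coordinate $z=s+it$. For a large number $L$, put $Z_L=\{|s|\le L\}$ and $r=L^{-4}$.

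**Definition 2.1.** A **block** is a holomorphic map $F(z,c)$ to $Y$, defined for $z$ near $Z_L$ and $c$ in an open set $V\subset\mathbb C^d$, such that each $F(z,\cdot)$ is a local biholomorphism. A pair $(F,c)$ is a **centre**.

A **junction** of sign $\pm$ at $(F,q)$ consists of a block $F'$, with parameter domain $V'$, and holomorphic maps
$$G:B(q,r)\to V',\qquad T:\{t\in\mathbb C/\mathbb Z:\ |\operatorname{Im}t|<1\}\times B(q,r)\to V'$$
such that:

1. $F(\pm L+it,c)=F'(\mp L+it,T(t,c))$ for real $t$;
2. $|T(t,c)-G(c)|\le e^{-L}$;
3. $G$ is injective, and $dG$ and $(dG)^{-1}$ have norm at most $L^2$.

**Definition 2.2.** A **relay** of length $L$ is a finite family of blocks with two sets $K^+,K^-$ of centres, satisfying two conditions. The $2r$-neighbourhood of $K^\pm$ is relatively compact in the parameter domains. At each centre $(F,q)$ within distance $r$ of $K^\pm$, there is a junction of sign $\pm$ with $(F',G(q))\in K^\pm$.

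**Theorem 2.3.** *There is $L_0=L_0(d)$ with the following property. Given a relay of length $L\ge L_0$, there is a $C^1$-neighbourhood $\mathcal N$ of $J_0$ such that, for all $J\in\mathcal N$ and $(F,p)\in K^+\cap K^-$, there is a $J$-holomorphic map $u:Z\to Y$ with*
$$u(0)=F(0,p),\qquad u(z)=F(z,h(z)),\quad |h(z)-p|\le L^{-4}\quad(z\in Z_L).$$

Only the restriction of $J$ to a compact subset of $Y$ is involved.

### 2.2 Proof of Theorem 2.3

Let $\mathcal B=W^{3/4,4}(\mathbb R/\mathbb Z,\mathbb C^d)$ be the space of boundary traces of $W^{1,4}$ functions. In the scalar case it is a Banach algebra. The projections $\Pi_-,\Pi_0,\Pi_+$ onto negative, zero and positive frequencies are bounded. Write $\mathcal B=\mathcal B_-\oplus\mathbb C^d\oplus\mathcal B_+$.

Holomorphic maps act on $\mathcal B$ through their power series. If $\Psi$ is holomorphic near $c$ and $\xi\in\mathcal B_\pm$ is small, then
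$$\Psi(c+\xi)-\Psi(c)\in\mathcal B_\pm. \tag{1}$$
In this proof $C$ depends only on $d$. Put $\rho=L^{-5}$ and $\theta=e^{-L/2}$.

**Step 1: one block.** The map $F(z,h(z))$ is $J$-holomorphic if and only if
$$\partial_sh+i\partial_th=-(\partial_cF)^{-1}(J-J_0)\,(i\,\partial_zF+\partial_cF\,\partial_th). \tag{2}$$
Attach to $h\in W^{1,4}(Z_L)$ the data $x=(\xi^-,c,\xi^+)$, where
$$\xi^\pm=\Pi_\pm h(\pm L+i\,\cdot),\qquad c=\Pi_0h(i\,\cdot).$$
Give $x$ the maximum of the three norms. The linear map $h\mapsto(\bar\partial h,x)$ is an isomorphism onto $L^4\times\mathcal B_-\times\mathbb C^d\times\mathcal B_+$. The holomorphic function with data $x$ is
$$h^0_x=c+\sum_{n>0}\xi^+_ne^{2\pi n(z-L)}+\sum_{n<0}\xi^-_ne^{2\pi n(z+L)}.$$

Restrict to data within $\rho$ of $(0,p',0)$, where $(F,p')\in K^+\cup K^-$. Near the corresponding functions $h_x^0$, the right side of (2) is a map $W^{1,4}\to L^4$ whose bound and Lipschitz constant are $O(\|J-J_0\|_{C^1})$. The implied constant depends only on the relay.

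The contraction principle therefore gives a solution $h_x$ of (2) with data $x$. Both $h_x-h_x^0$ and its Lipschitz constant in $x$ tend to zero, uniformly, as $J\to J_0$. By the formula for $h_x^0$, we can fix $\mathcal N$ so that the three functions of $x$
$$h_x(\pm L+i\,\cdot)-(c+\xi^\pm),\qquad h_x(0)-c \tag{3}$$
are bounded by $e^{-L}$ and are $e^{-L}$-Lipschitz.

**Step 2: one junction.** Take a junction of sign $+$ at $(F,q)$, with $|q-p'|\le\rho$. Let $x$ be data for $F$ as above. Let $x'$ be data for $F'$ within $\rho$ of $(0,G(q),0)$. The two pieces of curve fit together if
$$h_{x'}(-L+it)=T(t,h_x(L+it)).$$
By (3), conditions 2 and 3 of Definition 2.1, and the Cauchy estimates, this equation has the form
$$c'+\xi'^-=G(c+\xi^+)+\mathcal R(x,x'),$$
where the bound and the Lipschitz constant of $\mathcal R$ are at most $L^Ce^{-L}$. It is implied by the system
$$\xi'^-=\Pi_-\mathcal R,\qquad c'=G(c)+\Pi_0\mathcal R,\qquad \xi^+=G^{-1}\big(G(c)-\Pi_+\mathcal R\big)-c. \tag{4}$$

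The last expression lies in $\mathcal B_+$ by (1). As a holomorphic function of $(c,\Pi_+\mathcal R)$, it vanishes when the second argument does, and its first two derivatives are bounded by $L^C$. Hence, for large $L$, system (4) reads
$$(\xi'^-,\ c'-G(c),\ \xi^+)=S(x,x'), \tag{5}$$
with $S$ bounded by $\theta$ and $\theta$-Lipschitz. For a junction of sign $-$, exchange the superscripts $+$ and $-$.

**Step 3: finite chains.** Consider centres $(F_j,p_j)$, $|j|\le N$, with $(F_0,p_0)=(F,p)$. Suppose that consecutive ones are linked by junctions as in Step 2, directed away from $j=0$. The unknown is $X=(x_j)_{|j|\le N}$, with $|x_j-(0,p_j,0)|\le\rho$. Impose (5) at each junction, together with
$$c_0=p-\big(h_{x_0}(0)-c_0\big),\qquad \xi_N^+=\xi_{-N}^-=0.$$
Each component of $X$ is prescribed exactly once, so these conditions form a fixed point equation $X=\Phi_N(X)$.

Put $M=4L^2$ and $\|X\|=\max_jM^{-|j|}|x_j|$. The terms $G(c_j)$ contribute at most $L^2/M=1/4$ to the Lipschitz constant of $\Phi_N$. All other terms contribute at most $\theta M$. So $\Phi_N$ is $\frac12$-Lipschitz for large $L$.

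**Step 4: choice of the junctions.** For $N=0$ there is a fixed point within $2\theta$ of $(0,p,0)$. Suppose that $X^{(N)}$ is a fixed point of $\Phi_N$ with
$$|x_j^{(N)}-(0,p_j,0)|\le\rho/2\quad\text{for all }j. \tag{6}$$
Choose junctions of sign $\pm$ at the *actual* centres $(F_{\pm N},c^{(N)}_{\pm N})$, as in Definition 2.2. Let $(F_{\pm(N+1)},p_{\pm(N+1)})\in K^\pm$ be their images. Extend $X^{(N)}$ by $x_{\pm(N+1)}=(0,p_{\pm(N+1)},0)$.

The map $\Phi_{N+1}$ moves this extension only at indices $|j|\ge N$, and by at most $\theta$. It therefore preserves the ball of radius $2\theta M^{-N}$ around the extension. This ball lies in its domain, because $2\theta M\le\rho/2$. We obtain a fixed point with
$$|x_j^{(N+1)}-x_j^{(N)}|\le2\theta M^{|j|-N}.$$
Summing over the successive stages shows that $x_j$ never moves by more than $4\theta M$ from $(0,p_j,0)$. For large $L$ this is less than $\rho/2$, so (6) persists.

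The same estimate shows that each $x_j^{(N)}$ converges as $N\to\infty$. For the limits, set
$$u(z+2Lj)=F_j(z,h_{x_j}(z)),\qquad z\in Z_L.$$
This map is continuous and locally $W^{1,4}$, and it solves the Cauchy–Riemann equation almost everywhere. It is therefore smooth and $J$-holomorphic. Finally $h_{x_0}(0)=p$, and $|h_{x_0}-p|\le C\rho\le L^{-4}$. ∎

## 3. Holomorphic cylinders in elliptic K3 surfaces

Let $\pi:X\to\mathbb P^1$ be an elliptic fibration of a K3 surface, and let $\Omega$ be a holomorphic symplectic form. We do not assume that $\pi$ has a holomorphic section.

### 3.1 Smooth sections and their periods

A smooth $(1,0)$-form $\alpha$ on the base defines a vector field $\xi_\alpha$ by $\Omega(\xi_\alpha,\cdot)=\pi^*\alpha$. It is tangent to the fibres. Let $e^\alpha$ be its time-one flow. On each fibre this is a holomorphic action of the cotangent line of the base, and Cartan's formula gives
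$$(e^\alpha)^*\Omega=\Omega+\pi^*d\alpha. \tag{7}$$
Over the set $B^0$ of regular values, the stabilizers form a bundle of lattices $\Lambda\subset T^*B^0$, whose local sections are holomorphic.

A smooth local section $\sigma$ of $\pi$ passes only through regular points of $\pi$. Near such a point there are coordinates with $\pi=x$ and $\Omega=dy\wedge dx$. So $\sigma$ is holomorphic if and only if $\sigma^*\Omega=0$. The **period** of a global smooth section is $P(\sigma)=\int\sigma^*\Omega$.

**Lemma 3.1.** *There are finitely many smooth sections $\sigma_j$ whose periods $P_j$ contain $0$ in the interior of their convex hull.*

*Proof.* By Kodaira's theory [Hu, §11.5], $X$ is obtained from its Jacobian fibration by regluing with maps $e^{\alpha_{ab}}$, where $(\alpha_{ab})$ is a cocycle of holomorphic $1$-forms. This cocycle is a smooth coboundary, so the zero section gives a smooth section $\sigma$ of $\pi$.

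The compactly supported smooth sections $\alpha$ of $T^*B^0/\Lambda$ form a group. By (7),
$$P(e^\alpha\sigma)=P(\sigma)+\int d\alpha.$$
It is enough to show that the numbers $\int d\alpha$ span $\mathbb C$ over $\mathbb R$.

The group of such $\alpha$ maps onto $H^1_c(B^0,\Lambda)\simeq H_1(B^0,\Lambda)$. By the Leray sequence, the cycles $e^\alpha\sigma-\sigma$ and a fibre therefore span $H_2(\pi^{-1}B^0,\mathbb R)$. If the numbers $\int d\alpha$ lay on a real line, some form $\eta=\operatorname{Re}(\lambda\Omega)$ with $\lambda\neq0$ would vanish on this space. Its class would then be dual to a combination of components of singular fibres. Since $\eta$ vanishes on these components, we would get $\int\eta^2=0$. But $\eta^2$ is a positive volume form. ∎

### 3.2 Sections with two logarithmic poles

Fix a regular value of $\pi$. Choose a coordinate $x$ centred there such that $dx$ is a primitive section of $\Lambda$. On a small disc $D=\{|x|<6R\}$, a local holomorphic section gives
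$$\pi^{-1}(D)=(D\times\mathbb C)/\big(y\sim y+1\sim y+\tau(x)\big),\qquad\Omega=dy\wedge dx.$$
Write $[x,y]$ for the class of $(x,y)$.

Let $k$ be a large integer and put $v_j=P_j/k$. We may assume that $|v_j|\le R/8$. By Lemma 3.1, for $k$ large there is $\mu\in(0,R/8)$ such that
$$\text{for each }|w|\le R\text{ there are }j,j'\text{ with }\quad|w+v_j|\le R-\mu,\quad|w-v_{j'}|\le R-\mu. \tag{8}$$
Indeed, this is clear for $|w|\le R/2$. Otherwise choose $j$ with $\operatorname{Re}(\bar wP_j)$ below a fixed negative constant, and $j'$ with $\operatorname{Re}(\bar wP_{j'})$ above a fixed positive one.

**Proposition 3.2.** *For each $j$ there is a holomorphic map $U_j:Z\times\{|w|<2R\}\to X$ with the following properties, where $w^-=w$ and $w^+=w+v_j$.*

*(a) The map $\pi\circ U_j(\cdot,w)$ is a biholomorphism from $Z$ onto $\mathbb P^1\setminus\{w^-,w^+\}$.*

*(b) There are holomorphic functions $\psi_j^\pm$ such that, as $\operatorname{Re}z\to\pm\infty$, the map $U_j$ has a lift to $D\times\mathbb C$ of the form*
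$$\big(w^\pm,\ -ikz+\psi_j^\pm(w)\big)+O\big(e^{-2\pi|\operatorname{Re}z|}\big). \tag{9}$$
*The error is holomorphic and $i$-periodic in $z$, and the estimate is locally uniform in $w$.*

*(c) $U_j^*\Omega=-ik\,dz\wedge dw$. In particular, $U_j$ is a local biholomorphism.*

*Proof.* Choose an affine coordinate $\zeta$ on $\mathbb P^1$ which is finite on $D$, and set
$$q_w=\frac{\zeta-\zeta(w^-)}{\zeta-\zeta(w^+)}.$$
Outside $\{|x|\le3R\}$, take the branch of $\log q_w$ that vanishes at $\zeta=\infty$. Let $\chi$ be a cutoff equal to $1$ on $\{|x|\le4R\}$ and supported in $\{|x|\le5R\}$. Put
$$\alpha_w=\frac{k}{2\pi i}\,\chi\,\log q_w\;dx.$$
The ambiguity of this form is a multiple of $k\,dx\in\Lambda$. So $e^{\alpha_w}$ is well defined over $\mathbb P^1\setminus\{w^\pm\}$.

There, $d\alpha_w$ is supported in the annulus $4R\le|x|\le5R$. Extend it by zero at $w^\pm$. Stokes' formula gives
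$$\int d\alpha_w=-\frac{k}{2\pi i}\oint_{|x|=4R}\log q_w\,dx=\frac{k}{2\pi i}\oint x\,\frac{dq_w}{q_w}=k(w^--w^+)=-P_j.$$
Thus $\sigma_j^*\Omega+d\alpha_w$ has integral zero. There is a unique smooth $(1,0)$-form $\beta_w$ on $\mathbb P^1$ with
$$d\beta_w=-\sigma_j^*\Omega-d\alpha_w,$$
and it depends holomorphically on $w$. By (7), the section $e^{\alpha_w+\beta_w}\sigma_j$ is holomorphic over $\mathbb P^1\setminus\{w^\pm\}$. It is also holomorphic in $w$. Parametrize it by $q_w=e^{2\pi z}$. This defines $U_j$ and gives (a).

Over $\{|x|<4R\}$, the section is
$$y=\frac k{2\pi i}\log q_w+\psi(x,w),$$
with $\psi$ smooth. The function $\psi$ is holomorphic away from $w^\pm$, hence everywhere. Near each end of $Z$, $x$ is a holomorphic function of $(e^{\mp2\pi z},w)$ with limit $w^\pm$. This gives (b), with $\psi_j^\pm(w)=\psi(w^\pm,w)$.

Finally, write $U_j^*\Omega=g\,dz\wedge dw$. By (b), $g(\cdot,w)$ tends to $-ik$ at both ends of $Z\simeq\mathbb C^*$. It is therefore constant. ∎

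### 3.3 The relay

Choose $C_0$ so that, for all $|x|\le4R$, every complex number is within $C_0$ of the lattice $\frac ik(\mathbb Z+\mathbb Z\tau(x))$. Fix $A\ge C_0$. By (c), the maps
$$F_j\big(z,(a,w)\big)=U_j(z+a,w),\qquad|a|<A+1,\quad|w|<3R/2,$$
are blocks. Define
$$K^+=\{(F_j,(a,w)):|a|\le A,\ |w+v_j|\le R-\mu\},$$
$$K^-=\{(F_j,(a,w)):|a|\le A,\ |w|\le R-\mu\}.$$

**Proposition 3.3.** *For all sufficiently large $L$, these data form a relay of length $L$.*

*Proof.* Constants may now depend on all the data except $L$. Let $(F_j,q)$ be within $r$ of $K^+$. For $(a,w)$ near $q$, write $w'=w+v_j$. At $q$ we have $|w'|\le R$. By (8), there is $j'$ with $|w'+v_{j'}|\le R-\mu$ at $q$. For integers $m,m'$, define $G(a,w)=(a',w')$ by
$$a'=a+2L+\frac ik\Big(\psi_j^+(w)-\psi_{j'}^-(w')+m\,\tau(w')+m'\Big). \tag{10}$$
By the choice of $C_0$, we can choose $m,m'$ so that $|a'|\le A$ at $q$. Any such choice has $m=O(L)$ and $(F_{j'},G(q))\in K^+$. The map $G$ is injective, and $dG$ and its inverse are $O(L)$.

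Let $N^+(t,c)$ be the leading term of (9) for $F_j(L+it,c)$. Let $N^-(t,c')$ be the leading term for $F_{j'}(-L+it,c')$. Let
$$\gamma(x,y)=(x,\ y+m\tau(x)+m')$$
be the deck transformation corresponding to $m,m'$. Formula (10) says exactly that
$$N^-(t,G(c))=\gamma\big(N^+(t,c)\big).$$

The lifts $\widetilde F_j,\widetilde F_{j'}$ differ from these leading terms by $O(e^{-2\pi L})$ for $|\operatorname{Im}t|<1$. The map $\gamma$ is $O(L)$-Lipschitz, and the derivative of $N^-(t,\cdot)$ has bounded inverse. By the inverse function theorem, the equation
$$\widetilde F_{j'}(-L+it,T)=\gamma\big(\widetilde F_j(L+it,c)\big)$$
has a unique solution $T(t,c)$ near $G(c)$. It is holomorphic and satisfies $T-G=O(Le^{-2\pi L})$. It is $1$-periodic in $t$, because both lifts are translated by $(0,k)$ when $t$ increases by $1$. This is a junction of sign $+$.

Near $K^-$, choose $j'$ with $|w-v_{j'}|\le R-\mu$ by (8). Then use the inverse of the map (10) from $F_{j'}$ to $F_j$. The same estimates give a junction of sign $-$. ∎

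## 4. Stability of non-hyperbolicity for K3 surfaces

### 4.1 The elliptic case

**Theorem 4.1.** *Let $\pi:X\to\mathbb P^1$ be an elliptic K3 surface. Every regular value has a neighbourhood $W$ such that, for all $J$ sufficiently $C^1$-close to $J_0$, each point of $\pi^{-1}(W)$ lies on a non-constant entire $J$-curve, and $d_J$ vanishes on $\pi^{-1}(W)\times\pi^{-1}(W)$.*

*Proof.* Take $W=\{|x|<R/8\}$. We choose a large number $A_1$, put $A=A_1+C_0+1$, then choose $L$ large. Finally we take $J$ in the neighbourhood given by Proposition 3.3 and Theorem 2.3. Cylinders $Z\to X$ give entire curves by composition with $\mathbb C\to Z$.

Put $w_*=R/2$. Both $w_*$ and $w_*+v_1$ have modulus between $3R/8$ and $5R/8$. So $U_1(\cdot,w_*)$ contains a holomorphic section $\Sigma$ over $\{|x|\le R/4\}$, and $(F_1,(0,w_*))\in K^+\cap K^-$. Theorem 2.3 gives a $J$-cylinder $u_*$, a piece of which is $O(L^{-4})$-close to $\Sigma$.

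Now let $Q=[x,y]\in\pi^{-1}(W)$. Choose the representative $y$ so that the solution $a$ of $-ika+\psi_1^-(x)=y$ is within $C_0$ of $-A_1$. By (9) and the inverse function theorem, there is $(a,w)$ with
$$U_1(a,w)=Q,\qquad|a+A_1|\le C_0+1,\qquad w-x=O(e^{-2\pi A_1}).$$
The centre $(F_1,(a,w))$ lies in $K^+\cap K^-$. Theorem 2.3 gives a $J$-cylinder $u_Q$ with $u_Q(0)=Q$. On $\{|z|\le C_0+1\}$, its distance in $X$ from the vertical disc $z\mapsto[x,y-ikz]$ is
$$O(A_1e^{-2\pi A_1})+O_{A_1}(L^{-4}).$$
In particular, $u_Q$ is not constant.

The vertical disc crosses $\Sigma$ transversally at some point with $|z|\le C_0$. These crossings form a compact family as $Q$ varies in the closure of $\pi^{-1}(W)$. By invariance of local degree, they persist under uniformly small continuous perturbations of both discs. For $A_1$ and then $L$ large, every $u_Q$ therefore meets $u_*$. Hence all points of $\pi^{-1}(W)$ are at $d_J$-distance zero from one another. ∎

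### 4.2 Proof of Theorem B

A *Wehler surface* is a smooth surface of degree $(2,2,2)$ in $(\mathbb P^1)^3$. It is a K3 surface, and its projections to $\mathbb P^1$ are elliptic fibrations. Cantat and Dujardin [CD, Theorem 2.1] prove that, on a very general Wehler surface $X'$, no non-empty proper Zariski closed subset is invariant under $\operatorname{Aut}(X')$.

Let $S$ be the union of the singular fibres of one projection of such an $X'$. Then $\bigcap_{g\in\operatorname{Aut}X'}g(S)$ is empty. So every point lies on a smooth fibre of some elliptic fibration. By compactness, finitely many open sets $\pi^{-1}(W)$ from Theorem 4.1 cover $X'$. Intersect the corresponding neighbourhoods of $J_0$. Since $X'$ is connected, it is stably degenerate.

Let $X$ have Picard number at most $19$, so that its period $\Pi$ is not rational. By Lemma 1.3, it is enough to find the period of such an $X'$ in the orbit closure of $\Pi$. If $\Pi$ contains no non-zero rational vector, this follows at once from Theorem 1.2.

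Otherwise $\Pi$ contains a primitive integral vector $v$. After an isometry, $v$ lies in the first summand of the K3 lattice $U\oplus(U^2\oplus E_8(-1)^2)$. Embed primitively in the second summand the lattice
$$N=\langle e_1,e_2,e_3\rangle,\qquad e_a^2=0,\quad e_a\cdot e_b=2\ \ (a\ne b).$$
The periods orthogonal to $N$ form a complex manifold $\mathcal D$ of dimension $17$. Those containing $v$ form a totally real submanifold $\mathcal D_v$ of real dimension $17$.

A very general point of $\mathcal D_v$ has Picard lattice exactly $N$. Since $N$ has no vector of square $-2$, the three isotropic classes define elliptic pencils which embed the corresponding K3 surface as a Wehler surface. Nearby points of $\mathcal D$ are also periods of Wehler surfaces. Those excluded in [CD] lie in a countable union of proper complex analytic subsets, and such a union cannot cover an open part of $\mathcal D_v$. So $\mathcal D_v$ contains the period of a suitable $X'$. By Theorem 1.2, $\mathcal D_v$ lies in the orbit closure of $\Pi$. ∎

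### 4.3 Proof of Theorem A

For Picard number at most $19$, apply Theorem B. A K3 surface of Picard number $20$ is projective, and every projective K3 surface of Picard number at least $5$ is elliptic [Hu, §11.1]. Theorem 4.1 applies to it. ∎

## 5. Applications

### 5.1 Hilbert schemes: proof of Theorem C

Let $X$ be elliptic. The complement $Y$ of the diagonals in $X^n$ maps to $X^{[n]}$ by a local biholomorphism. We construct a relay in $Y$.

Carry out the construction of Section 3 over $n$ discs $D^1,\dots,D^n$ with disjoint closures. For the integers $k$, use distinct large primes $k_1,\dots,k_n>n$. Let $C_0$ be a constant valid for all the discs. A product centre defines $n$ curves
$$f_l(z)=U^l_{j_l}(z+a_l,w_l),\qquad l=1,\dots,n.$$
We must keep them apart at equal values of $z$.

**Lemma 5.1.** *There are $\delta>0$ and $A_2$ with the following property. Suppose that $|a_l-lA_2|\le C_0$ and $|w_l|\le 3R_l/2$ for all $l$. Then each $a_l$ can be replaced by $a_l+i\nu_l/k_l$, with $\nu_l\in\{0,\dots,k_l-1\}$, so that*
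$$\operatorname{dist}(f_l(z),f_{l'}(z))\ge\delta\qquad(z\in Z,\ l\ne l').$$

*Proof.* There is a constant $C_1$ such that $f_l(z)$ lies over $D^l$ whenever $|\operatorname{Re}(z+a_l)|\ge C_1$. By symmetry, it suffices to compare $f_l$ with $f_{l'}$ in the region $|\operatorname{Re}(z+a_l)|\le C_1$.

In this region, (9) shows that $f_{l'}$ is uniformly close, as $A_2\to\infty$, to a line
$$\lambda(z)=[w^*,\ y^*-ik_{l'}z]$$
in a fibre over $D^{l'}$. The allowed changes of $a_{l'}$ alter $y^*$ by an integer, so they do not change $\lambda$.

The curve $f_l$ meets this fibre once, at a parameter $z_*$. Adding $i\nu_l/k_l$ to $a_l$ keeps the intersection point fixed and replaces $z_*$ by $z_*-i\nu_l/k_l$. It therefore moves $\lambda(z_*)$ by $-\nu_lk_{l'}/k_l$ in the coordinate $y$. As $\nu_l$ varies, we obtain $k_l$ distinct points of the fibre, at mutual distances at least some fixed $\delta_0>0$. At most one value of $\nu_l$ puts $\lambda(z_*)$ at distance less than $\delta_0/2$ from the intersection point.

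Since $k_l>n$, some $\nu_l$ avoids the bad values for all $l'$. Then $f_l(z)\ne\lambda(z)$ throughout the region. The data $z+a_l$, $w_l$ and $\lambda(z)$ range over a compact set, and the condition defining a good choice is closed. So the distance has a positive lower bound independent of $A_2$. Now take $A_2$ large. ∎

Take $A=nA_2+C_0+1$. Let $K^\pm$ consist of the product centres satisfying three conditions:

- each factor satisfies the conditions of Section 3.3;
- $|a_l-lA_2|\le C_0+1$ for all $l$;
- the curves $f_l$ stay $\delta$ apart.

Lemma 5.1, with all $w_l=0$, shows that $K^+\cap K^-\neq\emptyset$. Use as parameter domains the $L^{-2}$-neighbourhoods of $K^+\cup K^-$. By (9), the derivatives of the blocks with respect to the centre are $O(L)$. So for large $L$ the product blocks take values in $Y$.

Form products of the junctions of Proposition 3.3. In (10), first choose $(m,m')$ for each factor so that the new $a_l$ is within $C_0$ of $lA_2$. Then adjust $m'$ as in Lemma 5.1. The new centre lies in $K^\pm$. The map $T$ stays within $O(L^{-3})$ of it, hence in the parameter domain. We have obtained a relay.

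Pull back to $Y$ a structure $J$ close to $J_0$ on $X^{[n]}$. Theorem 2.3 gives a $J$-cylinder. It is non-constant, being close to a product of the curves $f_l$ on a fixed compact piece of $Z$. Thus $X^{[n]}$ is stably non-hyperbolic.

A very general manifold of $K3^{[n]}$ type has trivial Picard group, and its period contains no non-zero rational vector. Theorem 1.2 and Lemma 1.3 complete the proof. ∎

### 5.2 Kähler surfaces: proof of Corollary D

We show that a compact Kähler surface which is not minimal of general type is stably non-hyperbolic. It is enough to do so on a finite unramified cover.

If the surface is not minimal, or has Kodaira dimension $-\infty$, it contains a smooth rational curve of self-intersection at least $-1$. This curve is Fredholm regular, so it persists under small perturbations of $J_0$.

A minimal surface of Kodaira dimension $0$ is covered by a torus or a K3 surface. On a torus, every nearby $J$ is tamed by a constant Kähler form, and Bangert's theorem [Ba] gives an entire curve. For K3 surfaces we use Theorem A.

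Finally, let the surface be minimal of Kodaira dimension $1$, so that $K^2=0$. After a finite unramified cover, either $p_g>0$ or $p_g=q=0$ [Be, Chapter VI]. The Gromov invariant of $K$ in the first case, and of $2K$ in the second, is non-zero, by Taubes' theorem [Ta] and the wall-crossing formula [LL]. For every $J$ tamed by the Kähler form, some class $mK$ with $m>0$ is therefore represented by a non-empty $J$-curve $\sum m_aC_a$.

Suppose that every $C_a$ has geometric genus at least $2$. Adjunction and positivity of intersections give
$$C_a^2+K\cdot C_a\ge2,\qquad mK\cdot C_a\ge m_aC_a^2.$$
Together these force $K\cdot C_a>0$ for all $a$, contradicting $K^2=0$. So some $C_a$ is rational or elliptic, and $J$ is not hyperbolic. ∎
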